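\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\D}{\mathbf{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
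\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\keywords{Derived categories, Picard variety, Rouquier isomorphism}
\subjclass[2020]{14F08, 14K30}

\begin{document}

\title[The isogeny between Picard varieties of Fourier--Mukai partners]{The isogeny between the Picard varieties of derived equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setlength{\parskip}{.09 in}

\maketitle

\section{Introduction}

We work over the complex numbers and write $\D(X)$ for the bounded derived category of coherent sheaves on a smooth projective variety $X$. Popa and Schnell proved in \cite{PS}, Theorem A, that if $\D(X)\simeq \D(Y)$, then $\Pic^0(X)$ and $\Pic^0(Y)$ are isogenous. They conjectured that the two Picard varieties are themselves derived equivalent. We show that the distance between these two statements is controlled by one finite group. Let $A_X$ be the quotient of $\Aut^0(X)$ by its maximal connected affine subgroup. This abelian variety acts on $\Alb(X)$ by translations, and by the theorem of Nishi and Matsumura (\cite{Mat}; see \cite{PS}, \S2) the resulting homomorphism
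$$u_X\colon A_X\to \Alb(X)$$
has finite kernel. Set $K_X=\Ker u_X$. The first main result is

\begin{theoremalpha}\label{bound}
Let $X$ and $Y$ be smooth projective varieties with $\D(X)\simeq\D(Y)$. Then

\noindent
(1) $K_X\simeq K_Y$.

\noindent
(2) There is a finite subgroup $K\subset \Pic^0(Y)$, isomorphic to a direct summand of $K_X$, such that
$$\D\bigl(\Pic^0(X)\bigr)\simeq \D\bigl(\Pic^0(Y)/K\bigr).$$
\end{theoremalpha}

Derived equivalent abelian varieties are isogenous, so this contains the isogeny theorem of \cite{PS}. It also settles the conjecture in many cases.

\begin{corollaryalpha}\label{true}
Suppose $\D(X)\simeq\D(Y)$. If $K_X=0$, for instance if the Albanese map of $X$ is birational onto its image, then $\D(\Pic^0(X))\simeq\D(\Pic^0(Y))$. If the Albanese map is generically finite of degree $d$ onto its image, then the order of the group $K$ in Theorem \ref{bound} divides $d$.
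\end{corollaryalpha}

\begin{proof}
In the generically finite case, the kernel of $\Aut^0(X)\to\Alb(X)$ acts faithfully on a field extension of degree $d$. It is therefore finite, hence equal to $K_X$, and its order divides $d$.
\end{proof}

The second main result describes every relation that a derived equivalence imposes between $u_X$ and $u_Y$. For an abelian variety $A$ we write $\Lambda_A=H_1(A,\ZZ)$, so that $\Lambda_{\widehat A}=\Lambda_A^*$. Given a homomorphism of abelian varieties $u\colon A\to V$ with finite kernel, put $R(u)=A\times\widehat V$. We equip $\Lambda_{R(u)}=\Lambda_A\oplus\Lambda_V^*$ with the possibly degenerate symmetric form
\begin{equation}\label{form}
\langle (a,\xi),(a',\xi')\rangle=\xi(ua')+\xi'(ua).
\end{equation}
An isomorphism $R(u)\to R(u')$ is an \emph{isometry} if it preserves these forms. By \cite{Ro}, Th\'eor\`eme 4.18, an equivalence $\D(X)\simeq\D(Y)$ identifies the algebraic groups $\Aut^0\times\Pic^0$ of the two varieties. Dividing by the affine parts, we see that it induces an isomorphism $R(u_X)\to R(u_Y)$.

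\begin{theoremalpha}\label{classification}
Let $u\colon A\to V$ and $u'\colon B\to V'$ be homomorphisms of abelian varieties with finite kernels, and let $F\colon R(u)\to R(u')$ be an isomorphism. The following are equivalent:

\noindent
(a) $F$ is an isometry.

\noindent
(b) There are smooth projective varieties $X$ and $Y$, identifications $u_X\simeq u$ and $u_Y\simeq u'$, and an equivalence $\D(X)\simeq\D(Y)$ inducing $F$.

\noindent
In (b) one can take $\Aut^0(X)=A$ and $\Aut^0(Y)=B$.
\end{theoremalpha}

It follows that neither Theorem \ref{bound} nor the theorem of Popa and Schnell can be sharpened in its own terms.

\begin{corollaryalpha}\label{sharp}
(1) Two abelian varieties are the Picard varieties of a pair of derived equivalent smooth projective varieties if and only if they are isogenous.

\noindent
(2) For every finite abelian group $K$ there are derived equivalent $X$ and $Y$ with $K_X\simeq K$, such that the kernel of any isogeny from $\Pic^0(Y)$ to an abelian variety derived equivalent to $\Pic^0(X)$ contains a copy of $K$. Thus the conjecture of Popa and Schnell holds for all $X$ with $K_X\simeq K$ if and only if $K=0$.
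\end{corollaryalpha}

\begin{proof}
Let $P$ and $Q$ be isogenous, and choose an isogeny $u\colon Q\to\widehat P$. Its transpose on lattices defines an isogeny $u'\colon P\to\widehat Q$, and exchanging the factors is an isometry $R(u)\to R(u')$. Theorem \ref{classification} gives derived equivalent $X$ and $Y$ with
\begin{equation}\label{swap}
\Pic^0(X)\simeq P\simeq \Aut^0(Y),\qquad \Pic^0(Y)\simeq Q\simeq\Aut^0(X),\qquad K_X\simeq\Ker u.
\end{equation}
This proves (1). For (2), write $K=\bigoplus K_i$ with $K_i$ cyclic. Embed the $K_i$ in pairwise non-isogenous elliptic curves $E_i$ without complex multiplication. Take $Q=\prod E_i$ and $P\simeq\widehat P=\prod E_i/K_i$, with $u$ the quotient map. Since $K_i$ is cyclic, $\Hom(E_i,E_i/K_i)$ is generated by the quotient map, so every homomorphism $Q\to P$ kills $K$. Finally, any abelian variety derived equivalent to $P$ embeds in $P\times\widehat P\simeq P^2$ by Rouquier's theorem.
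\end{proof}

The varieties in (1) can be chosen of dimension independent of the isogeny. For example, any two isogenous elliptic curves are the Picard varieties of derived equivalent sixfolds; see Proposition \ref{dimension}.

The theorem of Popa and Schnell has been extended to arbitrary fields by Achter, Casalaina-Martin, Honigs and Vial \cite{Ho}, and to twisted equivalences by Lane \cite{La}. In both cases the conclusion is an isogeny with unspecified kernel. Further invariants attached to the Albanese map were found in \cite{CLP} and \cite{LO}, and Abuaf \cite{Ab} has proved the invariance of $h^{2,0}$. For abelian varieties, where $u_X$ is an isomorphism, the correspondence between equivalences and isometries is due to Orlov \cite{Or} and Polishchuk \cite{Po}; it is the model for Theorem \ref{classification} and is used in the proof. Our argument for (b)$\Rightarrow$(a) adapts Orlov's. Related steps appear in \cite{LO}, \S4, where the Rouquier isomorphism is lifted to Picard stacks, in Zuo's work on products of Fano and abelian varieties (\cite{Zu}, Lemma 3.4), and, in cohomological form, in the degree one argument of \cite{Ab}.

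In \S2 we show that equivalences induce isometries. Theorem \ref{bound} is deduced from this in \S4 by a computation with two idempotents. To realize a given isometry, we exhibit it as the invariant part of an isometry of \emph{unimodular} lattices with a finite group action. This is the main new construction (see \S3). The corresponding equivalence of abelian varieties is then spread out over a Godeaux--Serre variety. There are two obstructions to doing so, namely finding an invariant kernel and linearizing it, which are familiar from the work of Ploog \cite{Pl} and Magni \cite{Mag}. The first is removed by the choice of lattice, and the second by the choice of base.

\section{The Rouquier isomorphism in families}

Functors between derived categories are derived, and we identify Fourier--Mukai functors with their kernels. We start with a standard seesaw principle.

\begin{lemma}\label{seesaw}
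Let $G$ be a smooth variety, $Z$ a smooth projective variety, and $\FF,\GG\in\D(G\times Z)$. Suppose that for all closed points $r\in G$ we have $\FF_r\simeq\GG_r$, $\Hom(\GG_r,\GG_r)=\CC$ and $\Ext^{<0}(\GG_r,\GG_r)=0$. Then $\FF\simeq\GG\otimes p_G^*\NN$ for a unique $\NN\in\Pic(G)$.
\end{lemma}

\begin{proof}
The perfect complex $p_{G*}\mathcal{H}om(\GG,\FF)$ is locally represented by a complex of vector bundles in degrees $\geq0$. Its first differential has one-dimensional kernel at every point. Since $G$ is reduced, the degree zero cohomology is a line bundle $\NN$ compatible with base change. The evaluation map $\GG\otimes p_G^*\NN\to\FF$ is an isomorphism on all fibers, hence an isomorphism. For $\FF=\GG$ the identity trivializes $\NN$, so uniqueness follows from the projection formula.
\end{proof}

The kernel of an equivalence has the same self-extensions as $\OO_\Delta$, so it satisfies the conditions on $\GG_r$.

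Let $X$ be smooth and projective, and let $G=\Aut^0(X)\times\Pic^0(X)$. Fix $x_0\in X$, and let $\PP$ be the Poincar\'e bundle on $\Pic^0(X)\times X$, trivial along $x_0$. When $X$ is an abelian variety we take $x_0=0$. A point $r=(\varphi,\alpha)\in G$ gives the autoequivalence $\Theta_r=\varphi_*(\alpha\otimes -)$. Pushing $\PP$ forward along the graph of the action makes these into a family of kernels over $G$. As families over $G\times G$, we have
\begin{equation}\label{cocycle}
\Theta_r\circ\Theta_s\simeq\Theta_{rs}\otimes(\BB_X)_{r,s},
\end{equation}
where $\BB_X$ is the pullback of $\PP$ by $\bigl((\varphi,\alpha),(\varphi',\alpha')\bigr)\mapsto(\alpha,\varphi'x_0)$. Indeed, $\Theta_r\circ\Theta_s$ and $\Theta_{rs}$ are given by line bundles on the same graph, with fibers $\PP_{\alpha,\varphi'x}\otimes\PP_{\alpha',x}$ and $\PP_{\alpha\otimes\alpha',x}$. These are isomorphic for fixed $(r,s)$, because $\Aut^0(X)$ acts trivially on $\Pic^0(X)$. Their ratio is therefore found by setting $x=x_0$.

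A line bundle on $G\times G$ defines a bilinear form on $H_1(G,\ZZ)$, by evaluating its first Chern class on products of loops. For $\BB_X$ this form is, up to a universal sign,
$$b_X\bigl((a,\xi),(a',\xi')\bigr)=\xi(u_Xa').$$
Here $a'$ is replaced by its image in $\Lambda_{A_X}$, and we use that $u_X$ is induced by the orbit map of $x_0$ (\cite{PS}, Lemma 2.2).

Now let $\Phi\colon\D(X)\to\D(Y)$ be an equivalence with kernel $\EE$. Its Rouquier isomorphism $F_\Phi$ is characterized by $\Phi\circ\Theta_r\simeq\Theta_{F_\Phi(r)}\circ\Phi$. In terms of the kernel (\cite{PS}, Lemma 3.1 and (3.3)), $F_\Phi(\varphi,\alpha)=(\psi,\beta)$ means that
\begin{equation}\label{kernel}
(\varphi\times\psi)^*\EE\simeq(\alpha^{-1}\boxtimes\beta)\otimes\EE.
\end{equation}
By Lemma \ref{seesaw} there is a unique line bundle $\NN_\Phi$ on $G$ such that, as families,
$$\Phi\circ\Theta_r\simeq(\Theta_{F_\Phi(r)}\circ\Phi)\otimes(\NN_\Phi)_r.$$

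\begin{lemma}\label{isometry}
The form $F_\Phi^*b_Y-b_X$ is alternating. Consequently the induced isomorphism $R(u_X)\to R(u_Y)$ is an isometry. If $G$ is an abelian variety, then $F_\Phi^*b_Y-b_X=\pm c_1(\NN_\Phi)$.
\end{lemma}

\begin{proof}
Let $\mu$ be the multiplication of $G$. Compute $\Phi\circ\Theta_r\circ\Theta_s$ in two ways, applying \eqref{cocycle} either on $X$ or on $Y$. The uniqueness in Lemma \ref{seesaw} gives
$$(F_\Phi\times F_\Phi)^*\BB_Y\otimes\BB_X^{-1}\simeq\mu^*\NN_\Phi\otimes p_1^*\NN_\Phi^{-1}\otimes p_2^*\NN_\Phi^{-1}.$$
The form attached to the right-hand side evaluates $c_1(\NN_\Phi)$ on the Pontryagin product of two loops. It is alternating, since the rational homology of a connected Lie group is an exterior algebra. As \eqref{form} is the symmetrization of $b_X$, and $H_1(G,\ZZ)$ surjects onto $\Lambda_{R(u_X)}$, all the assertions follow.
\end{proof}

For abelian varieties much more is known.

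\begin{theorem}[\cite{Or}, \S\S3--4; see also \cite{Po} and \cite{Hu}, \S\S9.4--9.5]\label{orlov}
Let $T$ and $T'$ be abelian varieties. Every isometry $T\times\widehat T\to T'\times\widehat{T'}$ is the Rouquier isomorphism of an equivalence $\Phi\colon\D(T)\to\D(T')$. The other equivalences inducing it are the $\Phi\circ\Theta_s[k]$, with $s\in T\times\widehat T$ and $k\in\ZZ$. The kernel of $\Phi$ is a sheaf up to shift.
\end{theorem}

We need an equivariant version. If $E$ is an integral alternating form on a free abelian group $N$, a \emph{refinement} of $E$ is a function $\epsilon\colon N\to\ZZ/2$ with
$$\epsilon(m+m')=\epsilon(m)+\epsilon(m')+E(m,m').$$

\begin{lemma}\label{invariant}
Let a finite group $H$ act on abelian varieties $T$ and $T'$ by group automorphisms, and let $\widetilde F\colon T\times\widehat T\to T'\times\widehat{T'}$ be an $H$-equivariant isometry. Suppose that $E=\widetilde F^*b_{T'}-b_T$ has an $H$-invariant refinement $\epsilon$. Then $\widetilde F$ is induced by an equivalence whose kernel is a sheaf $\EE$ with $(h\times h)^*\EE\simeq\EE$ for all $h\in H$.
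\end{lemma}

\begin{proof}
Let $G=T\times\widehat T$, and let $\Phi$ be an equivalence inducing $\widetilde F$ whose kernel is a sheaf. By \eqref{cocycle}, replacing $\Phi$ by $\Phi\circ\Theta_s$, for $s=(t,\alpha)$, multiplies $\NN_\Phi$ by
$$\BB_T|_{\{s\}\times G}\otimes\BB_T^{-1}|_{G\times\{s\}}\simeq\alpha\boxtimes\PP^{-1}|_{\widehat T\times\{t\}}.$$
Each element of $\Pic^0(G)$ arises in this way exactly once. By Theorem \ref{orlov} and Lemma \ref{isometry}, $\Phi\mapsto\NN_\Phi$ is thus a bijection from the sheaf kernels inducing $\widetilde F$ to the line bundles on $G$ with a fixed first Chern class $\pm E$. This bijection is $H$-equivariant, because $H$ preserves the normalized Poincar\'e bundle and hence the families $\Theta$. By the Appell--Humbert theorem, the semicharacter $(-1)^\epsilon$ defines an $H$-invariant line bundle in that class.
\end{proof}

\section{Lattices with finite group actions}

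In this section a \emph{lattice} is a free abelian group $M$ of finite rank with a nondegenerate integral symmetric form, so that $M\subseteq M^*\subset M_\QQ$. A \emph{splitting} is an idempotent $e\in\End(M)$ whose adjoint is $1-e$; equivalently, its image and kernel are isotropic. A splitting preserves $M^*$. Two splittings $e,e'$ determine an alternating form
$$E(m,m')=\langle(e'-e)m,m'\rangle,\qquad\text{with } E(M,M^*)\subseteq\ZZ.$$
We want to enlarge $M$ to a unimodular lattice without losing either splitting. The tool is the following lemma. For odd $p$ it applies the usual construction of lattices from codes to an extended Reed--Solomon code.

\begin{lemma}\label{code}
For each prime $p$ there are a finite group $H_p$, an orthogonal representation $U$ of $H_p$ on a nondegenerate rational quadratic space, and $H_p$-stable finitely generated subgroups $U_0\subset U_1$ spanning $U$, such that
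$$U_0^*=U_0,\qquad U_1^*=pU_1\subset U_0,\qquad U_0^{H_p}=U_1^{H_p}=\ZZ v\ \text{ with }\ \langle v,v\rangle=1.$$
\end{lemma}

\begin{proof}
For $p=2$, take $U_0=\ZZ^2$ with the form $\mathrm{diag}(1,-1)$, and let $H_2=\ZZ/2$ change the sign of the second coordinate. Let $U_1$ be generated by $(\frac12,\pm\frac12)$, and put $v=(1,0)$.

For $p=2k+1$, let $U_0$ have an orthonormal basis consisting of $v$ and vectors $v_i$, $i\in\mathbb F_p$. Let $H_p$ be the group of affine maps $i\mapsto ai+b$ of $\mathbb F_p$. It acts by fixing $v$ and sending $v_i$ to $\left(\frac ap\right)v_{ai+b}$, where $\left(\frac ap\right)$ is the Legendre symbol. Then $U_0^{H_p}=\ZZ v$. Consider the subspace $\mathcal C\subset U_0/pU_0$ of all vectors
$$f_kv+\sum_if(i)v_i,\qquad f=f_0+f_1t+\dots+f_kt^k\in\mathbb F_p[t].$$
It has dimension $(p+1)/2$ and does not contain $v$. It is $H_p$-stable because $\left(\frac ap\right)\equiv a^k$. It is isotropic because $\sum_if(i)g(i)=-f_kg_k$ for $f,g$ of degree at most $k$. Thus $\mathcal C=\mathcal C^\perp$. Define $U_1$ by requiring $pU_1$ to be the preimage of $\mathcal C$ in $U_0$. Then $\mathcal C=\mathcal C^\perp$ gives $U_1^*=pU_1$, and $v\notin\mathcal C$ gives $U_1^{H_p}=\ZZ v$.
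\end{proof}

\begin{proposition}\label{unimodular}
Let $M$ be a lattice with splittings $e$ and $e'$. There are a finite group $H$, a rational orthogonal representation $U$ of $H$, a vector $v\in U^H$ with $\langle v,v\rangle=1$, and an $H$-stable unimodular lattice $N\subset M_\QQ\otimes U$ of full rank, such that:

\noindent
(i) $N^H=M\otimes v$;

\noindent
(ii) $e\otimes1$ and $e'\otimes1$ are splittings of $N$;

\noindent
(iii) the associated alternating form on $N$ has an $H$-invariant refinement.
\end{proposition}

\begin{proof}
Suppose that $nM^*\subseteq M$, and let $p$ be a prime dividing $n$. With the notation of Lemma \ref{code}, set
$$M'=M\otimes U_0+(M\cap pM^*)\otimes U_1.$$
The form is integral on $M'$, since $\langle U_1,U_1\rangle\subseteq\frac1p\ZZ$. Both splittings preserve $M'$, and so does every isometry of $M$. From $M\otimes U_0\subseteq M'\subseteq M\otimes U_1$ we get $(M')^{H_p}=M\otimes v$. The dual lattice is
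$$(M')^*=(M^*\otimes U_0)\cap\bigl((M+pM^*)\otimes U_1\bigr)=M\otimes U_0+pM^*\otimes U_1.$$
To see the second equality, note that all the groups involved lie between $pM^*\otimes U_1$ and $M^*\otimes U_1$, and intersect in the vector space $(M^*/p)\otimes(U_1/p)$. Since $nM^*\subseteq M\cap pM^*$, it follows that $\frac np(M')^*\subseteq M'$.

Repeating this step once for each prime factor of $n$, counted with multiplicity, we reach a unimodular lattice $N$. It satisfies (i) and (ii), with $H$ the product of the groups used and $U$ the tensor product of their representations.

For (iii), call a refinement \emph{good} if it vanishes on $M\cap2M^*$, the set of vectors pairing evenly with all of $M$. The initial lattice has a good refinement, because $E$ induces an alternating form on the $\mathbb F_2$-vector space $M/(M\cap2M^*)$. It now suffices to attach to each good refinement $\epsilon$ on $M$ a good $H_p$-invariant refinement $\epsilon'$ on $M'$, compatibly with automorphisms of $(M,e,e',\epsilon)$.

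If $p$ is odd, then $M'/2M'=(M/2M)\otimes U_0$ is an orthogonal sum of $p+1$ copies of $M/2M$, which $H_p$ permutes. We let $\epsilon'$ be the sum of the copies of $\epsilon$.

If $p=2$, put $M^\sharp=\frac12M\cap M^*$. Then $M'$ consists of the pairs $(m+z,z)$ with $m\in M$ and $z\in M^\sharp$. In the coordinates $(m,z)$ its alternating form is $E(m,m')+E(m,z')+E(z,m')$, so
$$\epsilon'(m,z)=\epsilon(m)+E(m,z)$$
is a refinement. The generator of $H_2$ acts by $(m,z)\mapsto(m+2z,-z)$. It preserves $\epsilon'$, since $E(m,z)\in\ZZ$ and $\epsilon(2z)=0$. Finally, suppose that $(m,z)$ pairs evenly with $M'$. Pairing with the elements $(0,z')$ shows that $\langle m,M^\sharp\rangle\subseteq2\ZZ$. As $M\subseteq M^\sharp$, this gives $\epsilon(m)=0$. It also shows that $E(m,z)=-\langle m,(e'-e)z\rangle$ is even. Hence $\epsilon'$ is good.
\end{proof}

\section{Proof of the main results}

A map between lattices of abelian varieties is called \emph{Hodge} if it respects the complex structures. These complex structures are orthogonal for the forms \eqref{form}, so adjoints of Hodge maps are Hodge.

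The following notation serves for both theorems. Let $u\colon A\to V$ and $u'\colon B\to V'$ have finite kernels, put $P=\widehat V$ and $Q=\widehat{V'}$, and let $F\colon A\times P\to B\times Q$ be an isometry. We use $F$ to identify
$$M=\Lambda_A\oplus\Lambda_P=\Lambda_B\oplus\Lambda_Q.$$
All four summands are isotropic. Let $e$ and $e'$ be the projections onto $\Lambda_P$ and $\Lambda_Q$ given by the two decompositions. Through $u$ and $u'$, the group $M$ embeds isometrically in each of the unimodular lattices
$$L=\Lambda_V\oplus\Lambda_P\qquad\text{and}\qquad L'=\Lambda_{V'}\oplus\Lambda_Q.$$

\begin{proof}[Proof of Theorem \ref{bound}]
By Lemma \ref{isometry} we are in the situation above, with $u=u_X$ and $u'=u_Y$. The map $M\to\Hom(M,\ZZ)$ given by the form is the sum of $u\colon\Lambda_A\to\Lambda_V$ and its transpose. The torsion subgroup of its cokernel is therefore isomorphic to $K_X\oplus K_X$, and likewise to $K_Y\oplus K_Y$. This proves (1). The rank of the same map is $4\dim A=4\dim B$, so $\dim P=\dim Q$.

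For (2), the plan is to conjugate $e'$ by a Hodge isometry of $M$ so that it extends to a splitting of $L$. Consider the Hodge endomorphisms of $M$
$$f=1-e,\qquad t=(e-e')^2,\qquad \nu=t(1-t),\qquad x=ee'f,\qquad y=fe'e.$$
Since $e$ and $e'$ are idempotent, $t$ commutes with both, and $ee'e=(1-t)e$, $fe'f=tf$. Hence
\begin{equation}\label{relations}
e'=(1-t)e+tf+x+y,\qquad xy=\nu e,\qquad yx=\nu f,\qquad x^2=y^2=0.
\end{equation}
We have $\langle em,m'\rangle=\langle m,(1-e)m'\rangle$, and similarly for $e'$. So $t$ is self-adjoint, while $x$ and $y$ are skew. For any $c$ in the ring $\ZZ[t]\subseteq\End(M)$, the map $\sigma=1+cx$ is thus a Hodge isometry with inverse $1-cx$. From \eqref{relations},
\begin{equation}\label{conjugate}
\sigma e'\sigma^{-1}=e+(c\nu-t)(e-f)+y+(1+ct)\bigl(1-c(1-t)\bigr)x.
\end{equation}

By Poincar\'e reducibility, there are an integer $n>0$ and a Hodge map $\rho\colon L\to\Lambda_A\subset L$ with $\rho|_M=nf$. The finite ring $\ZZ[t]/n^2\ZZ[t]$ is a product of local rings, and in each of them $t$ or $1-t$ is a unit. We can therefore choose $c$ so that the coefficient of $x$ in \eqref{conjugate} lies in $n^2\ZZ[t]$.

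We claim that each of the last three terms in \eqref{conjugate} then extends to a skew Hodge endomorphism of $L$. Extend $e$ and $f$ to the two projections of $L$, write $\dagger$ for adjoints on $L$, and let $\lambda\in\ZZ[t]$.
\begin{itemize}
\item As $eL\subseteq M$, the map $z=\lambda e$ is defined on $L$. For $m\in M$ and $l\in L$ we have $\langle m,\lambda el\rangle=\langle f\lambda m,l\rangle$, so $z^\dagger|_M=\lambda f$. Thus $z-z^\dagger$ extends $\lambda(e-f)$.
\item The formula $y=fe'e$ makes sense on $L$, and $\langle yl,l'\rangle=\langle e'el,el'\rangle=-\langle el,e'el'\rangle$. So this extension is skew.
\item The map $z=\lambda x\rho$ is defined on $L$. It satisfies $z|_M=n\lambda x$ and $z^\dagger|_M=-\rho^\dagger\lambda x$, and $\rho^\dagger z$ is skew. Thus $n(z-z^\dagger)-\rho^\dagger z$ is a skew extension of $n^2\lambda x$.
\end{itemize}
Consequently $\sigma e'\sigma^{-1}$ extends to a Hodge endomorphism $\pi$ of $L$ with $\pi+\pi^\dagger=1$.

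Let $\Lambda_1$ be the saturation of $\sigma\Lambda_Q$ in $L$, and $Q_1$ the corresponding abelian subvariety of $V\times P$. Since $\Lambda_1$ is primitive and isotropic of half rank, $\Lambda_1^\perp=\Lambda_1$. The map $\pi$ is the identity on $\Lambda_1$, so $\langle\pi L,\Lambda_1\rangle=\langle L,(1-\pi)\Lambda_1\rangle=0$. Therefore $\pi L=\Lambda_1$, and $\pi$ is a splitting. As $L$ is unimodular, the form identifies $\Ker\pi$ with $\Lambda_1^*$. We obtain an isometry $Q_1\times\widehat{Q_1}\simeq V\times\widehat V$, and Theorem \ref{orlov} gives
$$\D(Q_1)\simeq\D(V)\simeq\D(P).$$

Finally, $\sigma$ defines an isogeny $Q\to Q_1$ with kernel $K\simeq\Lambda_1/\sigma\Lambda_Q$. Let $\overline M$ be the saturation of $M$ in $L$, so that $\overline M/M\simeq K_X$. The idempotent $\pi$ preserves both $M$ and $\overline M$, with $\pi M=\sigma\Lambda_Q$ and $\pi\overline M=\Lambda_1$. Hence $K\simeq\pi(\overline M/M)$ is a direct summand of $K_X$.
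\end{proof}

For the second theorem we use the following fiberwise criterion (\cite{HLS}, Proposition 2.15). Let $X\to S$ and $Y\to S$ be smooth morphisms of smooth projective varieties. An object of $\D(X\times_SY)$ defines an equivalence $\D(X)\to\D(Y)$ if and only if its restriction to $X_s\times Y_s$ defines an equivalence for every closed point $s\in S$.

\begin{proof}[Proof of Theorem \ref{classification}]
Lemma \ref{isometry} shows that (b) implies (a). Assume (a).

\emph{Step 1: removing the radical.} The radical $M_0$ of $M$ is a primitive Hodge sublattice of both $\Lambda_P$ and $\Lambda_Q$. Its orthogonal complement in $L_\QQ$ is $M_\QQ$. Choose a Hodge complement $M_1$ of $(M_0)_\QQ$ in $M_\QQ$. The space $M_1^\perp\subset L_\QQ$ is nondegenerate and contains $(M_0)_\QQ$ as an isotropic subspace of half dimension.

This subspace has an isotropic Hodge complement in $M_1^\perp$. Indeed, take any Hodge complement and replace each of its vectors $w$ by $w-\frac12w_0$, where $w_0\in(M_0)_\QQ$ pairs with that complement in the same way as $w$. So $L_\QQ$ is the orthogonal sum of $M_1$ and the hyperbolic space $(M_0\oplus M_0^*)_\QQ$. The same holds for $L'_\QQ$. We may therefore identify $L_\QQ=L'_\QQ$ by a Hodge isometry which is the identity on $M$.

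Choose a subgroup $M_2\subset L\cap L'$ spanning a complement of $M_\QQ$, and let $\widetilde M=M\oplus M_2$. This is a nondegenerate lattice in which $M$ is primitive. Since $\Lambda_P+\Lambda_Q\subseteq\widetilde M\subseteq L\cap L'$, we have
$$\widetilde M=(\widetilde M\cap\Lambda_V)\oplus\Lambda_P=(\widetilde M\cap\Lambda_{V'})\oplus\Lambda_Q.$$
Thus $e$ and $e'$ extend to Hodge splittings of $\widetilde M$.

\emph{Step 2: an equivariant equivalence of abelian varieties.} Apply Proposition \ref{unimodular} to $\widetilde M$, and identify $\widetilde M$ with $N^H$. Give $N_\RR=\widetilde M_\RR\otimes U$ the complex structure coming from the first factor. The kernels of $e\otimes1$ and $e'\otimes1$ on $N$ are the lattices of abelian varieties $T$ and $T'$ with $H$-actions, isogenous to powers of $V$ and $V'$. Since $N$ is unimodular,
$$N=\Lambda_T\oplus\Lambda_T^*=\Lambda_{T'}\oplus\Lambda_{T'}^*.$$
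This is an $H$-equivariant isometry $\widetilde F\colon T\times\widehat T\to T'\times\widehat{T'}$, and $\widetilde F^*b_{T'}-b_T$ is the alternating form attached to the two splittings. Lemma \ref{invariant} provides an $H$-invariant sheaf $\EE$ on $T\times T'$ which is the kernel of an equivalence inducing $\widetilde F$.

We have $\Lambda_T^H=\widetilde M\cap\Lambda_V$ and $(\Lambda_T^*)^H=\Lambda_P$. Hence $A$ embeds in $T$ as an abelian subvariety fixed pointwise by $H$, and $P$ embeds in $\widehat T$. The dual of the second embedding is an $H$-invariant homomorphism $T\to V$ which restricts to $u$ on $A$. The same statements hold for $T'$, and $\widetilde F$ restricts to $F$ on $A\times P$.

Let $C$ be the abelian variety with lattice $M_0^*$. The inclusions of $M_0$ give $H$-invariant surjections $\gamma\colon T\to C$ and $\gamma'\colon T'\to C$ with connected kernels. Put $T_0=\Ker\gamma$. Since the annihilator of $M_0$ in $(\Lambda_V)_\RR$ is $(\Lambda_A)_\RR$, we have
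\begin{equation}\label{lie}
A\subseteq T_0,\qquad(\Lie T_0)^H=\Lie A.
\end{equation}

\emph{Step 3: the kernel is relative over $C$.} Define $\delta\colon T\times T'\to C$ by $\delta=\gamma p_1-\gamma'p_2$. By \eqref{kernel}, $\EE\otimes\delta^*\alpha\simeq\EE$ for all $\alpha\in\Pic^0(C)$. A coherent sheaf on $C$ invariant under tensoring by $\Pic^0(C)$ has finite support. (Otherwise, pull back to the normalization of a curve in the support, divide by torsion, and take determinants.) Applying this to the direct image under $\delta$ of a sufficiently ample twist of $\EE$, we find that $\delta(\operatorname{Supp}\EE)$ is finite.

Since $\End(\EE)=\CC$, this set is a single point $c_0$, and the maximal ideal of $c_0$, which acts on $\EE$ by nilpotent endomorphisms, annihilates $\EE$. After replacing $\gamma'$ by $\gamma'+c_0$, we can thus view $\EE$ as a sheaf on $T\times_CT'$.

By \eqref{kernel}, every translation of $T$ is the first component of a translation of $T\times T'$ preserving $\EE$ up to a line bundle. Such translations preserve $T\times_CT'$ and act transitively on $C$. Generic flatness now shows that $\EE$ is flat over $C$. By the fiberwise criterion, its restriction over each point of $C$ defines an equivalence.

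\emph{Step 4: the varieties.} The pairs consisting of $h\in H$ and an isomorphism $(h\times h)^*\EE\simeq\EE$ form a central extension $\widetilde H$ of $H$ by $\CC^*$. It acts on $\EE$, with $\CC^*$ acting by scalars. Take the sum of $k\geq4$ copies of the representation of $\widetilde H$ induced from the standard character of $\CC^*$. Then $H$ acts on the associated projective space $\mathbb P$, freely outside a subset of codimension at least $k$.

Following Godeaux and Serre \cite{Se}, let $W\subset\mathbb P$ be the preimage of a general two-dimensional linear section of $\mathbb P/H$, for a sufficiently ample embedding. It is a smooth, simply connected complete intersection surface with ample canonical bundle, and $H$ acts freely on it. For one of the two line bundles $\mathcal L=\OO_W(\pm1)$, the subgroup $\CC^*$ acts trivially on $\EE\boxtimes\mathcal L$. This sheaf is therefore $H$-linearized.

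Let $Z\subset C\times\mathbb P^3$ be a smooth, sufficiently ample divisor. Its canonical bundle is ample, and $\pi_1(Z)\simeq\pi_1(C)$ by the Lefschetz theorem. Letting $H$ act trivially on $Z$, define
$$X=\bigl((T\times_CZ)\times W\bigr)/H,\qquad Y=\bigl((T'\times_CZ)\times W\bigr)/H,\qquad S=Z\times(W/H).$$
These are smooth connected projective varieties, and $X$ and $Y$ are smooth over $S$. The pullback of $\EE\boxtimes\mathcal L$ to $(T\times_CT'\times_CZ)\times W$ descends to a sheaf $\FF$ on $X\times_SY$. It is flat over $S$, and its fibers are fibers of $\EE$ over $C$. By the fiberwise criterion, $\FF$ defines an equivalence $\Phi\colon\D(X)\to\D(Y)$.

\emph{Step 5: the invariants of $X$ and $Y$.} Let $\widetilde X=(T\times_CZ)\times W$. Comparing the homotopy sequences of the $T_0$-bundles $\widetilde X\to Z\times W$ and $T\to C$ shows that $\pi_1(\widetilde X)\simeq\pi_1(T)$. Hence $H^1(X,\ZZ)$ injects into $(\Lambda_T^*)^H=H^1(V,\ZZ)$. On the other hand, $T\to V$ induces a morphism $X\to V$, and pullback by it is a right inverse of this injection. Therefore $\Alb(X)=V$.

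The variety $Z\times W$ has no vector fields, and the relative tangent bundle of $\widetilde X$ over it is $\Lie T_0\otimes\OO$. So \eqref{lie} gives $H^0(X,T_X)=\Lie A$. As $A$ acts faithfully on $X$ by translations along the fibers over $S$, we conclude that $\Aut^0(X)=A$ and $u_X=u$. In the same way $\Aut^0(Y)=B$ and $u_Y=u'$.

It remains to see that $F_\Phi=F$. Suppose that $F(a,\alpha)=(b,\beta)$, so that \eqref{kernel} holds for $\EE$ and the translations by $a$ and $b$. These translations commute with $H$, and $\alpha,\beta$ are pulled back from $V,V'$. Both sides of \eqref{kernel} thus carry actions of $\widetilde H$, with $\CC^*$ acting by scalars. The homomorphisms between them form a one-dimensional representation $\chi$ of $H$. It follows that \eqref{kernel} holds for $\FF$ after twisting $\beta$ by the line bundle on $W/H$ associated with $\chi^{\pm1}$. Since $H$ has finitely many characters, the homomorphism $F_\Phi-F$ has finite image. As $A\times P$ is connected, it is zero.
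\end{proof}

The dimension of the varieties just constructed grows with the exponent of $\Ker u$. For Corollary \ref{sharp}(1) this can be avoided by using a family with infinite monodromy.

\begin{proposition}\label{dimension}
Any two isogenous abelian varieties $P$ and $Q$ of dimension $g$ are the Picard varieties of derived equivalent smooth projective varieties of dimension $\max(2g+2,\,g+5)$.
\end{proposition}

\begin{proof}
Write $\widehat P=Q/K$, put $k=\max(g,3)$, and embed $K$ in $(\ZZ/n)^{2k}$ for some $n\geq3$. Consider the fine moduli space of principally polarized abelian $k$-folds with symplectic level $n$ structure. Its fundamental group $\Gamma\subset\mathrm{Sp}_{2k}(\ZZ)$ has no nonzero invariants in $\QQ^{2k}$, and has finite abelianization by property (T) (\cite{BHV}, Chapter 1). The boundary of the Satake compactification has codimension $k\geq3$. A general two-dimensional linear section $S$ is therefore a smooth projective surface inside the moduli space, and $\pi_1(S)=\Gamma$ by the Lefschetz theorem for quasi-projective varieties (\cite{GM}, Part II, \S5.1).

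Let $\mathcal U\to S$ be the universal family. The level structure makes $K$ a constant subgroup scheme of $\mathcal U$. Let $X=(Q\times\mathcal U)/K$, with $K$ embedded diagonally, and let $Y\to S$ be the dual abelian scheme. Both have dimension $g+k+2$. By Mukai's theorem \cite{Mu} and the fiberwise criterion, the Poincar\'e bundle gives $\D(X)\simeq\D(Y)$.

An abelian scheme over $S$ with fiber $T$ has fundamental group $\Lambda_T\rtimes\Gamma$. Restriction to the fiber thus identifies the Picard variety of its total space with the abelian subvariety of $\widehat T$ whose lattice is $(\Lambda_T^*)^\Gamma$. For $X$ we have $T=(Q\times\mathcal U_s)/K$, and this subvariety is the dual of $T/\mathcal U_s=Q/K$, namely $P$. For $Y$ it is the subvariety of $T$ with lattice $\Lambda_T^\Gamma$, namely $Q$.
\end{proof}

\begin{remark}
Linear growth in $g$ is necessary. If $P$ is simple and not isomorphic to $Q$, then $A_X\neq0$, so $u_X$ is surjective and $\dim X\geq g$. We have not determined the smallest possible dimension. Nor does Theorem \ref{classification} prescribe the affine part of $\Aut^0$, which is trivial in our construction.
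\end{remark}

\begin{remark}
In \cite{PS}, Remark 3.2, it is suggested that the image of $\Pic^0(Y)$ in $\Aut^0(X)$ might be derived equivalent to the image of $\Pic^0(X)$ in $\Aut^0(Y)$. In the examples \eqref{swap} these images are $Q$ and $P$. They can therefore be any two isogenous abelian varieties.
\end{remark}

\begin{thebibliography}{BHV}

\bibitem[Ab]{Ab}
R. Abuaf, {Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties}, preprint arXiv:2611.11708.

\bibitem[BHV]{BHV}
B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge 2008.

\bibitem[CLP]{CLP}
F. Caucci, L. Lombardi and G. Pareschi, {Derived invariance of the Albanese relative canonical ring}, arXiv:2206.10739.

\bibitem[GM]{GM}
M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer 1988.

\bibitem[HLS]{HLS}
D. Hern\'andez Ruip\'erez, A. C. L\'opez Mart\'in and F. Sancho de Salas, {Relative integral functors for singular fibrations and singular partners}, J. Eur. Math. Soc. \textbf{11} (2009), 597--625.

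\bibitem[Ho]{Ho}
K. Honigs, {Derived equivalence, Albanese varieties, and the zeta functions of $3$-dimensional varieties}, with an appendix by J. Achter, S. Casalaina-Martin, K. Honigs and Ch. Vial, arXiv:1604.00042.

\bibitem[Hu]{Hu}
D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford 2006.

\bibitem[La]{La}
T. Lane, {Twisted derived equivalences between abelian varieties}, preprint arXiv:2601.16871.

\bibitem[LO]{LO}
M. Lieblich and M. Olsson, {Derived equivalences over base schemes and support of complexes}, arXiv:2208.14378.

\bibitem[Mag]{Mag}
P. Magni, {Derived equivalences of generalized Kummer varieties}, arXiv:2208.11183.

\bibitem[Mat]{Mat}
H. Matsumura, {On algebraic groups of birational transformations}, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur. (8) \textbf{34} (1963), 151--155.

\bibitem[Mu]{Mu}
S. Mukai, {Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

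\bibitem[Or]{Or}
D. Orlov, {Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. \textbf{66} (2002), 569--594.

\bibitem[Pl]{Pl}
D. Ploog, {Equivariant autoequivalences for finite group actions}, Adv. Math. \textbf{216} (2007), 62--74.

\bibitem[Po]{Po}
A. Polishchuk, {Symplectic biextensions and a generalization of the Fourier--Mukai transform}, Math. Res. Lett. \textbf{3} (1996), 813--828.

\bibitem[PS]{PS}
M. Popa and Ch. Schnell, {Derived invariance of the number of holomorphic $1$-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{44} (2011), 527--536.

\bibitem[Ro]{Ro}
R. Rouquier, {Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu \textbf{10} (2011), 713--751.

\bibitem[Se]{Se}
J.-P. Serre, {Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City (1958), 24--53.

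\bibitem[Zu]{Zu}
H. Zuo, {Fourier--Mukai partners and autoequivalences of moduli spaces of vector bundles}, preprint arXiv:2609.30435.

\end{thebibliography}
\end{document}
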